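\documentclass{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cc}{\mathsf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fv}{\mathfrak v}
\newcommand{\mP}{\mathfrak P}
\newcommand{\ol}{\overline}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\begin{document}
\title[Asymptotic Fermat's Last Theorem in odd degree]{The Asymptotic Fermat's Last Theorem\\ over Totally Real Fields of Odd Degree}
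\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a totally real field of odd degree having a prime above $3$ whose ramification index is divisible by neither $4$ nor $9$. We prove that for all large primes $p$ the equation
\[
a^p+b^p+c^p=0,\qquad a,b,c\in K,
\]
forces $abc=0$. Nothing is assumed about $S$-unit equations, class groups or the factorization of $2$. In particular, the asymptotic Fermat's Last Theorem holds over every totally real field of degree $3$, $5$ or $7$. Quadratic reciprocity and a non-vanishing theorem for Dedekind sums modulo $2$ show that a solution must reduce to a cusp at some prime above $2$. Automorphy and level lowering for a Frey motive of rank three show that it cannot.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Historical background}
Wiles' proof of Fermat's Last Theorem \cite{Wiles} was carried over to $\Q(\sqrt2)$ by Jarvis and Meekin \cite{JM}. Freitas and Siksek \cite{FS} then proved that the Fermat equation with large prime exponent has only trivial solutions over any totally real field whose $S$-unit equation passes a certain test, subject in some cases to the Eichler--Shimura conjecture. This settled five-sixths of the real quadratic fields. Freitas, Kraus and Siksek \cite{FKS} found further families by class field theory, and Freitas and Kraus \cite{FK} have recently reached density one among real quadratic fields.

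The conclusion is expected to hold over every totally real field. The known criteria, however, depend on the units or the class group of the field, and they fail in simple cases. For example $\Q(\zeta_7)^+$ does not pass the test of \cite{FS}, because $2$ is inert and the field contains two units with sum $1$. We know of no degree greater than $1$ in which all totally real fields have been treated.

\subsection{Our results}
Consider, over a number field $K$ and for an odd prime $p$, the equation
\begin{equation}\label{eqn:Fermat}
a^p+b^p+c^p=0 .
\end{equation}
We say that the \textbf{asymptotic Fermat's Last Theorem} holds over $K$ if \eqref{eqn:Fermat} has \textbf{non-trivial} solutions (those with $abc\neq0$) for only finitely many $p$. We shall need one local assumption:
\[
\textbf{(R)}\quad\text{some prime $\fv\mid 3$ of $K$ has ramification index divisible by neither $4$ nor $9$.}
\]

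\begin{thm}\label{thm:main}
The asymptotic Fermat's Last Theorem holds over every totally real field of odd degree that satisfies (R).
\end{thm}

If (R) fails then $[K:\Q]$ is a sum of $4$'s and $9$'s. If moreover $[K:\Q]$ is odd, then some ramification index above $3$ is a multiple of $9$. This gives the following.

\begin{cor}
The asymptotic Fermat's Last Theorem holds over every totally real field
\begin{enumerate}
\item[(i)] of degree $3$, $5$, $7$, $11$, $15$, $19$ or $23$;
\item[(ii)] of odd degree in which $3$ is at most tamely ramified;
\item[(iii)] that is Galois over $\Q$ of odd degree not divisible by $9$.
\end{enumerate}
\end{cor}

To a non-trivial solution we attach
\[
x=-a/c,\qquad y=-b/c,\qquad \lambda=x^p=1-y^p .
\]
A prime is \textbf{cuspidal} for $t\in K\setminus\{0,1\}$ if $t$ reduces to $0$, $1$ or $\infty$ modulo that prime. It is cuspidal for the solution if it is cuspidal for $\lambda$; for coprime integers $a$, $b$, $c$ this means that it divides $abc$. Theorem~\ref{thm:main} is immediate from the next two theorems.

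\begin{thm}\label{thm:cusp}
For each odd $d$ there is a constant $B_d$ with the following property. If $K$ is any number field of degree $d$ and $p>B_d$, then every non-trivial solution of \eqref{eqn:Fermat} has a cuspidal prime above $2$.
\end{thm}

\begin{thm}\label{thm:nocusp}
Let $K$ be a totally real field satisfying (R). For all large $p$, no non-trivial solution of \eqref{eqn:Fermat} has a cuspidal prime above $2$.
\end{thm}

Some remarks on scope are in order.
\begin{itemize}
\item The constants in all three theorems are ineffective.
\item Theorem~\ref{thm:cusp} is false for $d=2$, because of the solution $(1,\zeta_3,\zeta_3^2)$.
\item Assumption (R) serves only to prove that a mod $p$ representation is irreducible (Lemma~\ref{lem:three}). We have not been able to remove it.
\item The proof of Theorem~\ref{thm:nocusp} uses the preprint \cite{BLL} of Bartlett, Le Hung and Levin, through Theorem~\ref{thm:BLL} below. The Eichler--Shimura conjecture plays no part.
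\end{itemize}

\subsection{Limitations of the Frey curve}
Level lowering turns the Frey curve $Y^2=X(X-a^p)(X+b^p)$ into a Hilbert newform of bounded level. Solutions of the $S$-unit equation produce such newforms, and two kinds survive the arguments of \cite{FS}. Those with multiplicative reduction above $2$ imitate a Fermat solution with a cuspidal prime above $2$. Those coming from two units with sum $1$ imitate a Fermat solution without one. A pair of such units is a genuine solution with exponent $1$, so to exclude the second kind one needs an argument that separates a large prime $p$ from $1$, even when $p\equiv1$ modulo every small number.

\subsection{Our approach to Theorem~\ref{thm:cusp}}
Quadratic reciprocity has been applied to \eqref{eqn:Fermat} before, with conclusions that depend on the residue class of $p$; see for example \cite{CES}. We apply it over $K(\zeta_p)$ to all the symbols $\{1-\zeta_px,\,1-\zeta_p^ky\}$, which are translates of Ross' element \cite{Ross} in $K_2$ of the Fermat curve. The resulting relations are a mod $2$ analogue of Mirimanoff's congruences. They say that $p-1$ generalized Dedekind sums with denominator $p$ all have the same parity. (For the general link between such symbols and Eisenstein cocycles see \cite{SV}.) To show that this happens for only finitely many $p$, we compare two such primes $p<p'$ modulo the least prime not dividing $p(p'-p)$. The comparison shows that a certain modular unit is a square, which its $q$-expansion rules out. This last step follows ideas of Kubert and Lang \cite{KL}.

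\subsection{Our approach to Theorem~\ref{thm:nocusp}}
Darmon \cite{Darmon} proposed rigid local systems of rank two as Frey objects. We use a hypergeometric system $T$ of rank three which, unlike the Frey curve, has good reduction at $2$. Level lowering therefore removes a cuspidal prime above $2$, and this contradicts purity.

The difficulty is that $T(\lambda)$ must be automorphic over a field that does not depend on $\lambda$, so potential automorphy is not enough. We join $T$ to the symmetric square of an elliptic curve by four congruences. Two of these are modulo $2$ and $3$, where we have no description of the local deformation rings. We avoid the need for one by Harris' tensor product trick (see \cite{BLGGT}), taking as second factor the system attached to one fixed Fermat solution, chosen by the pigeonhole principle. Tensor products are used to move between components in \cite{CEG} and \cite{Die} as well. We also use the prime switch of \cite{HSBT} and a variant of the good dihedral primes of \cite{KW}.

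\subsection{Notational conventions}
CM fields are totally imaginary, $F^+$ is the maximal real subfield of $F$, and $\cc$ is complex conjugation. We write $\omega=\zeta_3$, and $\epsilon$ for the cyclotomic character. A bar denotes reduction, semisimplified in the case of a representation. Solvable extensions are Galois. We use solvable base change and descent, and cyclic induction, as in \cite[\S2.2]{BLGGT}.

\section{Theoretical Background}

\subsection{Compatible systems}\label{sec:systems}
A \textbf{system} over a CM field $F$ is a weakly compatible family $V=(V_\iota)$ of representations of $G_F$, indexed by the embeddings $\iota:\ol\Q\to\ol\Q_q$ for all primes $q$, of odd rank, with distinct Hodge--Tate weights, and with $V^\cc\cong V^\vee$. Since the rank is odd, the sign conditions of \cite{BLGGT} hold for irreducible members. A system is \textbf{automorphic} if a Tate twist of it is attached to a cuspidal representation. A system of rank $3$ has \textbf{gap} $k$ if its weights are $\{-k,0,k\}$ at every embedding. A \textbf{Steinberg place} is one where the monodromy operator is regular nilpotent.

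We call a system of rank $3$ \textbf{good} if it has a Steinberg place and becomes automorphic over a Galois CM extension. A pure system with a Steinberg place is irreducible on every open subgroup. Indeed, the determinant of a proper subrepresentation would be an algebraic character, of weight $0$ at almost all places and of non-zero weight at the Steinberg place. In rank $3$ such a system is therefore good, by \cite[Theorem 5.4.1]{BLGGT}. By descent to decomposition fields and \cite{Car}, the Weil--Deligne representations of a good system are pure and independent of $\iota$ at all finite places, including those above $q$.

Let $\rho_1$, $\rho_2$ be $q$-adic representations of a decomposition group at $v$. We write $\rho_1\approx\rho_2$ if, on some open subgroup and in suitable bases, they have trivial reduction and lie on a common geometric component of the generic fibre of the lifting ring. For $v\mid q$ we mean the semistable lifting ring with fixed weights \cite{Kisin}. We use the following properties (compare \cite[\S\S1.3--1.4]{BLGGT}).
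\begin{itemize}
\item The relation is compatible with tensor products.
\item A pure representation is a regular point \cite{BG}, so it lies on only one component. On pure representations, $\approx$ is therefore an equivalence relation. The choice of bases does not matter, as any two are joined by a bounded irreducible family.
\item For $v\nmid q$, pure representations are equivalent exactly when their monodromy operators have the same Jordan type. (If the operators are equal, then on a small subgroup the Frobenius matrices are $\Phi$ and $\Phi z$ with $z$ close to $1$, and $\Phi z^s$ joins them.)
\item Pure representations with given weights, bounded conductor and residual image of bounded order fall into finitely many classes, since they are points of a single lifting ring over one finite extension.
\end{itemize}

\subsection{Lifting theorems at large primes}
A conjugate self-dual $r$-adic representation is \textbf{nice} if it is unramified almost everywhere, and potentially diagonalizable with distinct weights above $r$. Fontaine--Laffaille representations are potentially diagonalizable, and this property is preserved by restriction and tensor products \cite[\S1.4]{BLGGT}.

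\begin{thm}\label{thm:BLGGT}
Let $n$ be odd, $r\ge2n+2$ prime, and $F$ a CM field with $\zeta_r\notin F$. Let $\ol\rho:G_F\to\GL_n(\ol\F_r)$ be conjugate self-dual and irreducible on $G_{F(\zeta_r)}$.
\begin{enumerate}
\item[(i)] If one nice lift of $\ol\rho$ is automorphic, then all are.
\item[(ii)] Every nice lift belongs to a potentially automorphic system.
\item[(iii)] Let $S$ be a finite set of places of $F^+$ containing those above $r$ and those where $F$ or $\ol\rho$ ramifies. Choose polarized local lifts at $S$, potentially diagonalizable with distinct weights above $r$. Then some nice lift, unramified outside $S$, lies on the same local components.
\end{enumerate}
\end{thm}
These are Theorems 4.2.1, 4.5.1, 5.5.1 and 4.3.1 of \cite{BLGGT}. The requirement there that $S$ split in $F$ is removed in \cite[\S5]{BG}.

\begin{thm}[{\cite[Theorems 1.1, 1.2]{BLL}}]\label{thm:BLL}
For $r\ge5$, every potentially crystalline $r$-adic representation of rank $3$ and gap $1$ is potentially diagonalizable. If $\ol\rho$ is as in Theorem~\ref{thm:BLGGT} with $n=3$, and is the reduction of an automorphic system, then every nice lift of gap $1$ is automorphic.
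\end{thm}
In \cite{BLL} the places above $r$ split in $F$; this is arranged by solvable base change.

\subsection{A lifting theorem at small primes}
The next statement is a variant of Thorne's theorem \cite{Thorne} in which semistable components are allowed. We follow his method.

\begin{thm}\label{thm:small}
Let $q$ be any prime, $n$ odd, and $F$ a CM field containing $\zeta_4$ and $\zeta_q$. Let $\rho_1,\rho_2:G_F\to\GL_n(\ol\Q_q)$ be members of systems, with the same reduction $\ol\rho$, and with $\rho_1\approx\rho_2$ at every finite place. Suppose the projective image of $\ol\rho$ has a perfect normal subgroup $\Gamma$ of index prime to $q$, such that $H^1(\Gamma,\ad\ol\rho)=0$ and the lifts of the regular semisimple elements of $\Gamma$ span the matrix algebra. If $\rho_1$ is automorphic then so is $\rho_2$.
\end{thm}
\begin{proof}
After solvable base change, $F/F^+$ is unramified at finite places, and there is a finite set $S$ of places of $F^+$ as follows. Its places split in $F$, and include those above $q$ and those where some $\rho_i$ ramifies. At each of them $\ol\rho$ is trivial and the $\rho_i$ lie on a common component. We include one more place in $S$ in order to have a neat level. Let $\OO$ be a large coefficient ring. The completed tensor product $R^{\rm loc}$ of the reduced $\OO$-flat local lifting rings at $S$ is equidimensional of dimension $1+n^2\#S+D$, where $D=[F^+:\Q]n(n-1)/2$ \cite[Theorem A]{BG}.

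The pairing extends $\ol\rho$ to a homomorphism $G_{F^+}\to\GL_n\rtimes\Z/2$, so $G_{F^+}$ acts on $\ad=\ad\ol\rho$. Let $Q$ be a set of split places of norm $\equiv1\pmod{q^N}$ at which Frobenius has distinct eigenvalues. Let $R_Q$ be the deformation ring, framed at $S$, with these local conditions and arbitrary ramification at $Q$. By the Greenberg--Wiles formula it is generated over $R^{\rm loc}$ by
\[
h_Q-h^0(G_{F^+},\ad(1))+n\#Q-D
\]
elements. Here $h_Q$ is the dimension of the space of classes in $H^1(G_{F^+,S},\ad(1))$ that vanish at $Q$ and at infinity. The term $-D$ is correct for $q=2$ too, since the cocycles at a real place are the symmetric matrices. As $\zeta_q\in F$ we have $h^0=1$.

Let $F_\infty=F(\zeta_{q^\infty})$, and let $L/F_\infty$ be cut out by $\ad$. Suppose a class $\phi$ takes a value $X\ne0$ on $G_L$. Some regular semisimple $g\in\Gamma$ has $\Tr(gX)\ne0$, so that $X\notin(g-1)\ad$. By Chebotarev, for every $N$ we can kill $\phi$ with one place of $Q$. We may therefore choose $Q$, of size $s$ independent of $N$, so that all remaining classes are inflated from $\Gal(L/F^+)$. As $H^1(\Gamma,\ad)=0$, they are homomorphisms from $\Gal(F_\infty/F^+)\cong\Z/2\times\Z_q$ to the scalars. They vanish on $\Z/2$. For $q=2$ this is because the identity matrix is not a coboundary at a real place, a non-degenerate form of odd rank being non-alternating. Hence $h_Q\le1$, and $R_Q$ is a quotient of
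\[
R_\infty=R^{\rm loc}[[x_1,\dots,x_{ns-D}]].
\]

We now patch forms on the definite unitary group in the usual way \cite{Thorne}, with Iwahori level above $q$ and $n$ diamond operators at each place of $Q$. The Hecke algebras satisfy our local conditions by \cite{Car}. We obtain an $R_\infty$-module that is finite free over a power series ring in $n^2\#S+ns$ variables over $\OO$. That ring has the same dimension as $R_\infty$, so the support of the module is a union of components. The support contains $\rho_1$, which is pure and so lies on a single component. That component contains $\rho_2$, which is therefore automorphic.
\end{proof}

\subsection{Change of weight}
\begin{lem}\label{lem:weight}
Let $V$ be a good automorphic system of gap $1$ over $F$, with a Steinberg place prime to $q$. Suppose that the places above $q$ split in $F/F^+$, and that $\ol V_\iota$ is irreducible for a given $\iota$ above $q$. Then there is a good automorphic system $S$ of gap $3$ over $F$ such that
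\begin{enumerate}
\item[(i)] $\ol S_\iota\cong\ol V_\iota$;
\item[(ii)] $S$ and $V$ have the same inertial type and monodromy at each $v\nmid q$;
\item[(iii)] the conductor of $S$ at $q$ is bounded in terms of $F$ and that of $V$.
\end{enumerate}
\end{lem}
\begin{proof}
We descend $V$ to the definite unitary group $G$ in three variables \cite{Rog}. Let $R$ be the set of places prime to $q$ where $V$ or $F/F^+$ ramifies. Fix a level $U_q$ above $q$ at which $V$ occurs, which is torsion-free, and which acts trivially on the reduction of the algebraic representation $W$ of gap $3$. Let $\Pi_1$ and $\Pi_W$ be the spaces of forms of trivial weight and of weight $W$, of level $U_q$, unramified outside $qR$, and localized at $\ol V_\iota$. They are admissible representations of $G_R=\prod_{v\in R}G(F^+_v)$. Their constituents have cuspidal base change, so are tempered. Reducing modulo $q$ shows that each smooth irreducible representation of each compact open subgroup occurs $\dim W$ times as often in $\Pi_W$ as in $\Pi_1$. Hence
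\begin{equation}\label{eqn:traces}
\Tr\Pi_W(h)=\dim W\cdot\Tr\Pi_1(h)
\end{equation}
for all test functions $h$ supported on compact elements.

The component of $V$ at $R$ occurs in the induction of a discrete series representation. Let $\Theta$ be the set of constituents of the inductions of its unitary unramified twists. For a small compact open $U$ and tempered $\pi$, put $f(\pi)=\dim\pi^U$ if $\pi\in\Theta$ and $f(\pi)=0$ otherwise. Extend $f$ to standard modules by ignoring the unramified twist. Then $f$ is constant on each family of induced representations, so $f(\pi)=\Tr\pi(h)$ for some $h$, by the trace Paley--Wiener theorem \cite{BDK}. By the same constancy and parabolic descent, the orbital integrals of $h$ vanish at non-compact elements. So we may take $h$ to be supported on compact elements. Now \eqref{eqn:traces} shows that $\Pi_W$ has a constituent in $\Theta$, and its base change gives $S$.
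\end{proof}

\section{Computations}

\subsection{Odd cuspidal primes}
\begin{lem}\label{lem:odd}
Let $K$ be totally real and $\fq$ an odd prime of $K$. If $p$ is large, then $\fq$ is not cuspidal for any non-trivial solution. Moreover $\lambda$ has positive valuation at some odd prime.
\end{lem}
\begin{proof}
We may assume $K$ is Galois, and choose the class group representatives of \cite{FS} prime to $\fq$. By \cite[Corollary 2.1, Theorems 6 and 7, Lemma 3.3]{FS}, the Frey curve is congruent modulo a prime above $p$ to one of finitely many Hilbert newforms $f$ of level prime to $\fq$. If $\fq$ is cuspidal then $a_\fq(f)\equiv\pm(\mathrm N\fq+1)$. Since $|a_\fq(f)|<\mathrm N\fq+1$, this bounds $p$. For large $p$ we have $y\ne\pm1$, so $\lambda=1-y^p$ has a primitive prime divisor by Schinzel \cite{Sch}. Its norm is $\equiv1\pmod p$, so it is odd.
\end{proof}

\subsection{Hypergeometric sheaves}\label{sec:hyp}
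Let $\beta=(\beta_1,\beta_2,\beta_3)$ be a triple of non-zero elements of $\frac1N\Z/\Z$, and $\chi_j$ the corresponding power residue characters. Katz \cite[Chapter 8]{Katz} constructs a lisse sheaf of rank $3$ on $\PP^1\setminus\{0,1,\infty\}$ over $\Z[\zeta_N,1/N]$, tame and pure of weight $2$, with trace function
\[
t\longmapsto\sum_{x_1x_2x_3=t}\chi_1(1-x_1)\chi_2(1-x_2)\chi_3(1-x_3).
\]
Let $V_\beta$ be its Tate twist of weight $0$. The local monodromy $g_0$ is regular unipotent. The local monodromy $g_\infty$ has eigenvalues $e^{2\pi i\beta_j}$ (for a suitable orientation), with one Jordan block for each eigenvalue, and $g_1$ is a pseudo-reflection.

By Levelt's theorem \cite{BH} these data determine the geometric monodromy, and $g_0^{-1}$, $g_\infty$ may be taken to be companion matrices. The reduction of $V_\beta$ above $q$ is thus absolutely irreducible if no $\beta_j$ has $q$-power order. By the formula for the trace, it is then unchanged when the $\beta_j$ are altered by elements of $q$-power order.

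The fibres of $V_\beta$ lie in the second cohomology of a family of surfaces. As $g_0$ is regular unipotent, the limit mixed Hodge structure shows that they have gap $1$. Purity and the formula for the trace give $V_\beta^\cc\cong V_\beta^\vee$. So for totally real $t$ the fibre $V_\beta(t)$ is a system. At a place $v\nmid N$, inertia acts trivially if $v$ is not cuspidal. Otherwise it acts through $g_0^{v(t)}$, $g_1^{v(1-t)}$ or $g_\infty^{-v(t)}$. In particular $V_\beta(t)$ is good if $v(t)>0$ for some $v\nmid N$. Its conductor at any given place is bounded independently of $t$, because the coefficient field is fixed.

Our \textbf{Frey system} is $T(\lambda)$, where
\[
T=V_{(1/3,1/3,1/3)} .
\]
For $T$, the element $g_1$ is a transvection and $g_\infty$ is $\omega$ times a unipotent. We also put $T'=V_{(1/2,1/2,1/2)}$. The elliptic curve $Y^2=X^3+2X^2+\frac{t}{t-1}X$ has fibres $I_2$, $III^*$, $I_1$ at $t=0,1,\infty$. By Levelt's theorem, $T'$ is a twist of its symmetric square. Hence, by \cite{FHS} and \cite{GJ}, for each CM field $F$ the system $T'(t)$ is automorphic over $F$ for all but finitely many $t\in F^+$.

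\subsection{Residual images}
Fix a large prime $\ell\equiv23\pmod{24}$ and put $\bd=(1/\ell,2/\ell,3/\ell)$. We have congruences
\begin{equation}\label{eqn:chain}
T'\ \equiv_\ell\ V_{\frac12+\bd}\ \equiv_2\ V_{\bd}\ \equiv_3\ V_{\frac13+\bd}\ \equiv_\ell\ T ,
\end{equation}
where the subscript is the residue characteristic $q$. For the three inner terms $g_1$ and $g_\infty$ have finite order. At $v\nmid6\ell$ their fibres are thus Steinberg if $v(t)>0$, and potentially unramified otherwise.

\begin{lem}\label{lem:large}
Let $\ol V$ be one of the four reductions in \eqref{eqn:chain}, and $G$ its geometric projective monodromy group. If $\ell$ is large enough, the following hold.
\begin{enumerate}
\item[(i)] The socle $\Gamma$ of $G$ is $\PSL_2$, $\PSL_3$ or $\PSU_3$ over a field with at least $\ell$ elements. It is $\PSL_3$ if $q\le3$.
\item[(ii)] For any number field $L\ni\zeta_{6\ell}$ and all but finitely many $t\in L$, the projective image of $G_L$ on $\ol V(t)$ contains $\Gamma$.
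\item[(iii)] If the projective image of $\ol V(t)\otimes\ol V(t')$ contains $\Gamma\times\Gamma$, then it satisfies the hypothesis of Theorem~\ref{thm:small}.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The group $G$ is irreducible. It is not monomial: for $q=\ell$ it contains an element of order $q$, and for $q\le3$ it is generated by $g_1$ and $g_\infty$, which have order $\ell$. By Mitchell and Hartley \cite{MH}, a primitive group of large order has one of the stated socles, with $\PSL_2$ preserving a conic. For $q\le3$ the pseudo-reflection $g_1$ has order $\ell$. This excludes $\PSL_2$. It also excludes $\PSU_3$, since $-1$ is not a power of $q$ modulo $\ell$. So $\Gamma=\PSL_3(k)$ with $\ell\mid\#k-1$.

(ii) Enlarge $L$ so that the arithmetic and geometric projective monodromy groups agree. Let $X\to\PP^1$ be the resulting $G$-cover. If the image at $t$ is $H$, then $t$ lifts to an $L$-point of $X/H$. Suppose $H\not\supseteq\Gamma$. By \cite{LS} (or Dickson's list, for $\PSL_2$), a non-trivial element fixes a proportion $o(1)$ of $G/H$ as $\ell\to\infty$. Two of $g_0,g_1,g_\infty$ have order $\ell$ and the third has order at least $2$. By Riemann--Hurwitz, the genus $g$ of $X/H$ satisfies $2g-2\ge(\frac12-o(1))[G:H]>0$. Now apply Faltings' theorem.

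(iii) The index of $\Gamma$ in its normalizer is at most $3$ and prime to $q$. We have $H^1(\Gamma,\ad\ol V)=0$ (see \cite{GHT}), and the K\"unneth formula gives the same for $\Gamma\times\Gamma$. For $X\ne0$, the function $\Tr(X\cdot g\otimes g')\operatorname{disc}(g\otimes g')$ is a non-zero polynomial of bounded degree on the ambient algebraic group. As the field is large, it is non-zero at some element of $\Gamma\times\Gamma$.
\end{proof}

\subsection{The image of inertia at $3$}
\begin{lem}\label{lem:three}
Let $\fv$ be as in (R), and suppose that it is not cuspidal for $t\in K$. Then wild inertia at $\fv$ acts absolutely irreducibly on the mod $2$ reduction of at least one of $T(t)$, $T(1-t)$.
\end{lem}
\begin{proof}
Modulo $2$, the projective orders of $g_0,g_1,g_\infty$ are $4,2,4$. So the geometric projective monodromy group $G$ is a quotient of the triangle group $\Z[i]\rtimes\mu_4$. Let $A$ be the image of $\Z[i]$. A $2$-group cannot permute three lines transitively, nor act irreducibly in characteristic $2$. By Clifford's theorem $A$ is therefore irreducible, so $A=\Z[i]/3$ and $G=A\rtimes\mu_4$.

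The action of $G$ on its nine Sylow $2$-subgroups thus defines the cover induced by multiplication by $3$ on $E/\mu_4$, where $E$ is the curve $Y^2=X^3-X$. In the coordinate $s=X^2$ this cover is
\[
L(s)=\frac{s(s^2+6s-3)^4}{(3s^2-6s-1)^4}.
\]
It has no automorphisms, so the identification holds over $\Q(\omega)$.

Let $P\in E$ lie above $t$. As $\fv$ is not cuspidal, $P$ is defined over the maximal unramified extension $k$ of $K_\fv$. Inertia acts by affine maps on $L^{-1}(t)=\{P':3P'=P\}$. Let $e$ be the ramification index of $\fv$. As $E$ is supersingular at $3$, inertia acts on $E[3]$ through a cyclic group of order $8/\gcd(8,e)\ge4$, hence irreducibly. So wild inertia acts either through all translations or trivially. In the first case its projective image on $\ol T(t)$ is $A$, and we are done. In the second case inertia has a fixed point, so $t\in L(k)$.

Suppose then that $t=L(s)$ and $1-t=L(s')$ with $s,s'\in k$. Expanding gives
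\[
L(s)\equiv s^9+3s^7(s-1)^3(s+1),\qquad L(s)+L(1-s)\equiv1+3s^5(s-1)^5\pmod9 .
\]
Thus $s(s-1)$ is a unit, and $s'=1-s+z$ with $z$ in the maximal ideal $\mathfrak n$ of $k$. The equation $L(s)+L(s')=1$ becomes $z^9+3s^5(s-1)^5\equiv0\pmod{3\mathfrak n}$. Hence $9\mid e$, contrary to (R).
\end{proof}

\subsection{Behaviour at $p$}
Let $u$ be one of $t$, $1-t$, $1/t$. Let $\mathcal T$ be the reduction of $T(-1)$ above $p$. If $u=1/t$, we twist $\mathcal T$ by a cubic Kummer character of $u$, so that in each case its monodromy at $u=0$ is unipotent.

\begin{lem}\label{lem:FL}
Let $p$ be large, $k/\Q_p$ unramified with $\omega\in k$, and $0\ne x_0\in p\OO_k$. Then the fibre of $\mathcal T$ at $u=x_0^p$ is Fontaine--Laffaille with weights $0,1,2$.
\end{lem}
\begin{proof}
We may replace $k$ by unramified extensions. Write $W=\OO_k$. After a substitution $u=s^m$, the underlying family of surfaces has a projective semistable model near $s=0$. This model spreads out to all large residue characteristics. By Faltings \cite[Theorems 2.6, 2.6$'$ and 6.2]{Fal}, its second cohomology modulo $p$ is associated with a logarithmic Fontaine--Faltings module. Faltings' functor is fully faithful and its image is closed under subquotients. So $\mathcal T$ is associated with such a module $M$. The weights of $M$ are constant, and a smooth fibre shows that they are $0,1,2$.

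Pull $M$ back to $W[[z]]$ by $s=z^p$. As $ds/s=p\,dz/z$ and $pM=0$, the result $M'$ has no pole. Put $x=z^m$, so that $u=x^p$. The monodromy of $\mathcal T$ at $u=0$ has order $p$, so $\mathcal T$ extends to a lisse sheaf over $W[[x]][1/p]$. By full faithfulness $\mu_m$ acts on $M'$. It acts trivially on $M'/zM'$, because it does so on the fibre of $\mathcal T$ at $z=0$. Hence $M'$ descends to a module without pole over $W[[x]]$, associated with $\mathcal T$. Now specialize at $x=x_0$.
\end{proof}

\section{Automorphy of the Frey System}

\begin{thm}\label{thm:aut}
Let $K$ be totally real and $t_1,t_2,\ldots\in K\setminus\{0,1\}$. Suppose that each odd prime is cuspidal for only finitely many $t_i$, and that each $t_i$ has positive valuation at some odd prime. Then there is a CM field $F\supseteq K(\omega)$, Galois over $\Q$, over which infinitely many $T(t_i)$ are automorphic.
\end{thm}

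We may assume that $K$ is Galois, that the $t_i$ are distinct, and that $\ell$ is unramified in $K$. We pass to subsequences freely.

Base change is not available for non-solvable extensions, so we must keep track of many fields at once. A \textbf{frame} $(F,N)$ consists of a CM field $F$, Galois over $\Q$, and a finite Galois extension $N/F$. Its \textbf{members} are the CM fields $E\supseteq F$, Galois over $\Q$, that are linearly disjoint from $N$ over $F$. A \textbf{refinement} is a frame $(F',N')$ in which $F'$ is a member and $N'\supseteq N$. Members of a refinement are members of $(F,N)$.

\subsection{Tensoring with a fixed system}
\begin{lem}\label{lem:tensor}
Let $(F,N)$ be a frame with $\omega\in F$, let $\{k,k'\}=\{1,3\}$, and let $I$ be a good system of gap $k$ over $F$. There are a refinement, and primes $\ell_1,\ell_2>6\ell$ unramified in $F$, with the following property. Let $E$ be a member of the refinement, and $F\subseteq L\subseteq E$. Let $V$ be a good system of gap $k'$ over $L$, having a Steinberg place at which $I$ is unramified. Suppose that $L$ and $V$ are unramified above $\ell_1\ell_2$. Then $V$ is automorphic over $E$ if and only if $V\otimes I$ is.
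\end{lem}
\begin{proof}
\emph{Linking $I$ to an induced system.} Let $J$ be a system of gap $1$ induced from a conjugate self-dual Hecke character of a cyclic cubic CM extension of $F$. The determinants of $I$, $J$ and of the sheaf $T$ have finite order. Choose distinct large primes $\ell_1,\ell_2\equiv1\pmod3$, split in the coefficient fields, modulo which these determinants take values in the cubes. By \cite[Proposition 5.3.2]{BLGGT} we may suppose that $\ol I$ (modulo $\ell_1$) and $\ol J$ (modulo $\ell_2$) are irreducible over $F(\zeta_{\ell_1})$ and $F(\zeta_{\ell_2})$ respectively.

Let $\theta$ be the transpose inverse. Conjugate self-duality extends the projectivizations of $\ol I$ and $\ol J$ to homomorphisms $G_{F^+}\to\PSL_3(\F_{\ell_j})\rtimes\langle\theta\rangle$, and likewise for the sheaf $\ol T$. The geometric monodromy group of $T$ modulo $\ell_j$ is $\SL_3(\F_{\ell_j})$, since it is irreducible and contains a transvection. So the curve over $F^+$ that parametrizes $t$, together with $\PSL_3$-conjugacies of $\ol T(t)$ with $\ol I$ and with $\ol J$, is geometrically connected. It has points at every real place, because all involutions in the coset $\PSL_3\cdot\theta$ are conjugate.

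Let $N_1$ be the compositum of $N(\zeta_{\ell_1\ell_2})$ and the fields cut out by $\ol I$ and $\ol J$. Moret-Bailly's theorem \cite[Proposition 3.1.1]{BLGGT} gives a member $F'$ of $(F,N_1)$ and a point of the curve over $F'^+$. We may require its parameter $t$ to be non-cuspidal above $\ell_1\ell_2$, and to have positive valuation at some other large prime. Then $D=T(t)$ is good. It is potentially diagonalizable above $\ell_1\ell_2$ by Theorem~\ref{thm:BLL}. Up to conjugate self-dual twists of finite order, $D\equiv I$ modulo $\ell_1$ and $D\equiv J$ modulo $\ell_2$. Our refinement is $(F',F'N_1)$.

\emph{Modifying $V$.} Let $N_2$ be the Galois closure of $EN_1$ over $\Q$. The Lie algebras of $V$ and $I$ are simple, of type $A_1$ or $A_2$. The Steinberg place shows that the Lie algebra of $V\oplus I$ is their product. By Larsen's theorem \cite{Larsen} we may choose a large prime $r\equiv1\pmod{18}$, split in the coefficient fields, as follows. Modulo $r$, the representation $\ol V\otimes\ol I$ is irreducible over $N_2(\zeta_r)$. The projective image of $\ol V$ has a normal subgroup $\PSL_2(\F_r)$, $\PSL_3(\F_r)$ or $\PSU_3(\F_r)$, of index at most $3$, contained in the image of $G_{N_2(\zeta_r)}$.

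This subgroup contains all sixth powers, and an element with eigenvalues proportional to the cube roots of unity. So some $g\in G_{N_2}$ has such eigenvalues and has $\ol\epsilon(g)$ of order $3$. Choose a place $w$ of $L$ of degree one, split in $N_2$, with this Frobenius. Then $\ol V|_{G_w}$ has a lift induced from a character of the unramified cubic extension whose restriction to inertia has order $r$.

Choose a solvable CM extension $L'/L$, split at $w$ and above $\ell_1\ell_2$, over which $\ol V$ and $\ol\epsilon$ become trivial above $r$. We take it linearly disjoint from the compositum of $N_2(\zeta_r)$ and the fields cut out by $\ol V$ and $\ol I$ modulo $r$. Theorem~\ref{thm:BLGGT} gives a good system $V'$ of gap $9$ over $L'$ that is congruent to $V$ modulo $r$. We may take it nice at $r$, unramified above $\ell_1\ell_2$, and of the above type at $w$.

Modulo $\ell_j$, the group $G_w$ acts irreducibly on $\ol{V'}$ and trivially on $\ol I$ and $\ol J$. So $\ol{V'}\otimes\ol I$ and $\ol{V'}\otimes\ol J$ are irreducible over $EL'(\zeta_{\ell_1})$ and $EL'(\zeta_{\ell_2})$ respectively. Theorem~\ref{thm:BLGGT}(i) now applies over $EL'$, in both directions, to each of the congruences
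\[
V\otimes I\ \equiv_r\ V'\otimes I\ \equiv_{\ell_1}\ V'\otimes D\ \equiv_{\ell_2}\ V'\otimes J,\qquad V'\ \equiv_r\ V .
\]
By cyclic induction, $V'\otimes J$ is automorphic if and only if $V'$ is. Since $EL'/E$ is solvable, the lemma follows.
\end{proof}

\subsection{Crossing a congruence}
\begin{prop}\label{prop:cross}
Let $A$ be an inner term of \eqref{eqn:chain}, and $\iota$ the embedding of an adjacent congruence. Let $(F,N)$ be a frame with $F\supseteq K(\zeta_{12\ell})$. For each $i$, let $F_i/F$ be a solvable CM extension, Galois over $\Q$, and $S_i$ a good system of gap $3$ over $F_i$. Suppose that, for the members at $\iota$,
\begin{enumerate}
\item[(a)] each place of $F$ prime to $6\ell$ splits in $F_i$ for all large $i$;
\item[(b)] $\ol S_i\cong\ol A(t_i)$;
\item[(c)] at each $v\nmid6\ell$ we have $S_i\approx A(t_i)$, and $S_i$ is unramified at $v$ unless $v$ is cuspidal for $t_i$;
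\item[(d)] $S_i\approx S_j$ at all places of $F_iF_j$ above $6\ell$, for all $i$, $j$.
\end{enumerate}
Then, after passing to a subsequence, there is a refinement with this property: for each member $E$ and all large $i$, the system $A(t_i)$ is automorphic over $EF_i$ if and only if $S_i$ is.
\end{prop}
\begin{proof}
Write $A_i=A(t_i)$. By Section~\ref{sec:systems} we may assume that $A_i\approx A_j$ above $6\ell$ for all $i$, $j$. By (a), any given finite extension of $F$ is linearly disjoint from $F_i$ for large $i$. So we may fix $j$ such that $F_j$ is a member of $(F,N)$ and the projective image of $\ol A_j$ contains the group $\Gamma$ of Lemma~\ref{lem:large}. Refine the frame so that its members contain $F_j$ and preserve this property of $\ol A_j$. Then refine it twice more, by Lemma~\ref{lem:tensor} with $I=S_j$ and with $I=A_j$.

Let $E$ be a member and $i$ large. Then $EF_i$ is a member, and $A_i$ and $S_i$ satisfy the hypotheses of Lemma~\ref{lem:tensor}. So over $EF_i$, automorphy of $A_i$ is equivalent to that of $A_i\otimes S_j$, and automorphy of $S_i$ is equivalent to that of $S_i\otimes A_j$. These two products have the same reduction, by (b). They satisfy
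\[
A_i\otimes S_j\approx S_i\otimes A_j
\]
at every finite place: away from $6\ell$ by (c), and above $6\ell$ because $A_i\approx A_j$ and $S_j\approx S_i$. Apply Lemma~\ref{lem:large}(ii) over the extension of $E$ cut out by $\ol A_j$. It shows that the residual projective image contains $\Gamma\times\Gamma$ over $E$, and hence over the solvable extension $EF_i$. Theorem~\ref{thm:small} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aut}]
Say that a term $A$ of \eqref{eqn:chain} is \emph{automorphic on a frame} if, for each member $E$, the system $A(t_i)$ is automorphic over $E$ for all large $i$. We start with a frame whose base contains $K(\zeta_{12\ell})$ and an imaginary quadratic field in which $2$ and $3$ split. By Section~\ref{sec:hyp}, $T'$ is automorphic on it. We show that the property passes across each congruence, after refining the frame and taking a subsequence.

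Let $q=2$ or $3$, and suppose that the left-hand term $B$ is automorphic on $(F,N)$. Put $F_i=F$ and let $S_i$ be given by Lemma~\ref{lem:weight}, applied to $B(t_i)$. Then (a)--(c) hold for both sides of the congruence. The $S_i$ have bounded conductor above $6\ell$, so (d) holds on a subsequence. Two applications of Proposition~\ref{prop:cross} carry automorphy from $B(t_i)$ to $S_i$ over all members of a refinement, and from $S_i$ to the right-hand term.

Let $q=\ell$. Let $B\in\{T',T\}$ be the outer term, $A$ the inner term, and $K_0=K(\omega)$. Choose solvable CM extensions $K_i/K_0$, Galois over $\Q$, in which any given place prime to $6\ell$ splits for large $i$. We require that the places of $K_i$ that divide $6\ell$ or are cuspidal for $t_i$ split over $K_i^+$, and that $\ol B(t_i)$ and $\ol\epsilon$ are trivial at them. For large $i$ we have $\zeta_\ell\notin K_i$, and $\ol B(t_i)$ is irreducible over $K_i(\zeta_\ell)$ by Lemma~\ref{lem:large}.

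Theorem~\ref{thm:BLGGT} gives a good system $S_i$ over $K_i$ that lifts $\ol B(t_i)$. We take it equivalent to $\epsilon^3\oplus1\oplus\epsilon^{-3}$ above $\ell$, Steinberg at those $v\nmid6\ell$ with $v(t_i)>0$, and unramified elsewhere. Proposition~\ref{prop:cross} applies to $A$ and $S_i$, with $F_i=FK_i$.

It remains to compare $S_i$ with $B(t_i)$ over $EK_i$, for a member $E$. Let $E_0$ be the decomposition field in $E/K_0$ of a place above $\ell$. Then $E/E_0$ is solvable, and $\zeta_\ell\notin E_0K_i$ for large $i$. Also $B(t_i)$ is Fontaine--Laffaille above $\ell$. By Theorem~\ref{thm:BLGGT}(i) over $E_0K_i$, one of the two systems is automorphic over $EK_i$ if and only if the other is. Solvable descent to $E$ finishes this step.
\end{proof}

\section{Level Lowering and the Proof of Theorem~\ref{thm:nocusp}}
Suppose that there are non-trivial solutions with arbitrarily large exponents $p$ for which a prime $\mP\mid2$ is cuspidal. After scaling and passing to a subsequence, $a$, $b$, $c$ are integers that generate a fixed prime ideal $\fm\nmid6$ \cite[Lemma 3.2]{FS}. By Lemma~\ref{lem:odd}, the prime $\fv$ of (R) is not cuspidal. Exchanging $a$ and $b$ if necessary, Lemma~\ref{lem:three} shows that wild inertia at $\fv$ acts irreducibly on $T(\lambda)$ modulo $2$. As $T(\lambda)$ is good, the same is true modulo $p$.

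By Lemma~\ref{lem:odd} and Theorem~\ref{thm:aut}, we may assume that all the $T(\lambda)$ are automorphic over one field $F$. Let $L$ be the decomposition field in $F/K(\omega)$ of a place above $\fv$. By solvable descent they are automorphic over $L$.

Let $\kappa$ be the cubic Kummer character of $c^{\pm p}$, with the sign chosen to cancel the scalar part of $g_\infty$ at the primes dividing $c$. It is conjugate self-dual. Let $\rho$ be a $p$-adic member of $T(\lambda)\otimes\kappa$, restricted to $G_L$. For large $p$ it has the following properties.
\begin{enumerate}
\item[(i)] $\ol\rho$ is irreducible over $L(\zeta_p)$, because this field has a place unramified over $K(\omega)$ above $\fv$.
\item[(ii)] $\ol\rho$ is unramified outside $3p\fm$. Indeed, the valuations of $\lambda$ and $1-\lambda$ are multiples of $p$, so inertia acts through $p$-th powers of unipotent matrices. This includes the primes above $2$.
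\item[(iii)] $\ol\rho$ is Fontaine--Laffaille of gap $1$ above $p$. At cuspidal places this is Lemma~\ref{lem:FL}, and at the others $\rho$ is crystalline.
\item[(iv)] At a place $w\mid\mP$ of $L$, two Frobenius eigenvalues of $\ol\rho$ have ratio $\mathrm Nw$. This is because $\rho$ has non-zero monodromy at $w$.
\end{enumerate}
By (iii) and \cite[Proposition 3.2.7]{LTXZZ}, $\ol\rho$ has polarized crystalline lifts of gap $1$ above $p$. Above $3\fm$ we take $\rho$ itself as local lift; its conductor there is bounded. Theorem~\ref{thm:BLGGT}(iii) gives a lift $\rho'$ of gap $1$ that is crystalline above $p$, unramified outside $3p\fm$, and of bounded conductor. It is automorphic by Theorem~\ref{thm:BLL}.

Thus $\rho'$ comes from one of finitely many cuspidal representations of $\GL_3$ over $L$, independent of $p$, and all unramified at $w$. Their Frobenius eigenvalues $\alpha_1,\alpha_2,\alpha_3$ at $w$ are algebraic numbers of absolute value $1$. By (iv), a prime above $p$ divides the non-zero number
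\[
\prod_{i\ne j}(\alpha_i-\mathrm Nw\cdot\alpha_j).
\]
This bounds $p$, a contradiction. \qed

\section{Dedekind Sums Modulo $2$}\label{sec:ded}
The rest of the paper is independent of Sections 2--5, and we reuse some letters.

Let $\psi:\Z^2\to\F_2$ have period $M=2^\nu M_0$, with $M_0$ odd and $\nu\ge1$. Write
\[
\psi(i,j)=\sum\alpha^i\beta^jP_{\alpha,\beta}(i,j),\qquad \alpha,\beta\in\mu_{M_0}(\ol\F_2),
\]
where the $P_{\alpha,\beta}$ have period $2^\nu$. The \textbf{spectrum} of $\psi$ is the set of $(\alpha,\beta)$ with $P_{\alpha,\beta}\neq0$. A vector $v=(m,n)$ is \textbf{admissible} if $\alpha^m\beta^n\ne1$ on the spectrum. Equivalently,
\begin{equation}\label{eqn:adm}
\sum_{k=0}^{M_0-1}\psi(u+2^\nu kv)=0\qquad\text{for all }u .
\end{equation}

For admissible $v$, $w$, sum $\psi(i,j)s^it^j$ over the non-zero points of the anticlockwise sector from $v$ (included) to $w$ (excluded). Wide sectors are first subdivided along admissible rays. The sum is a rational function, regular at $s=t=1$, and we call its value there $Z(\psi;v,w)$. It is invariant under rational linear changes of variable of positive determinant, $\psi$ being extended by zero to $\Q^2$. As the sum over the whole plane is zero,
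\begin{equation}\label{eqn:cocycle}
Z(\psi;u,v)+Z(\psi;v,w)=Z(\psi;u,w)+\varepsilon\psi(0),
\end{equation}
where $\varepsilon$ depends only on the rays. Scaling by $2$ shows that $Z$ is unchanged if $\psi$ is replaced by
\[
\psi^\flat(u)=\psi(2^\nu u)+\mathbf 1_{u\notin2\Z^2}\sum_{k=0}^{\nu-1}\psi(2^ku).
\]
For a line $L$ modulo a prime not dividing $M$, let $\psi_L$ be the product of $\psi$ and the indicator function of $L$. Vectors admissible for $\psi$ are admissible for $\psi_L$. Let $e_1,e_2$ be the standard basis.

\begin{thm}\label{thm:ded}
Suppose that $e_1$ and $e_2$ are admissible for $\psi$, and that
\begin{enumerate}
\item[(a)] each $\beta$ occurs in at most one pair of the spectrum;
\item[(b)] $\psi^\flat(u)+\psi^\flat(-u)$ does not agree on $\Z^2\setminus2\Z^2$ with a function of odd period.
\end{enumerate}
Then there are only finitely many primes $p$ such that $Z(\psi_L;e_1,e_2)$ has the same value for all lines $L$ modulo $p$ other than the axes.
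\end{thm}

We need a lemma from analytic number theory.

\begin{lem}\label{lem:smooth}
Fix $C$. Let $\ell$ be a sufficiently large prime, $p$ any prime, and $\mathcal P$ the set of primes in $(C,\ell)$ other than $p$.
\begin{enumerate}
\item[(i)] Each non-zero class modulo $\ell$ contains a product $t\le\ell^{2.6}$ of distinct primes of $\mathcal P$.
\item[(ii)] Let $Q=Q_0\ell t$, where $Q_0\le C$ and $t$ is $1$ or as in (i). Each invertible class modulo $Q$ contains a product of distinct primes of $\mathcal P$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We count products $qq's$ in the class, where $q\in(\ell/2,\ell)$ and $q'\in(\ell/4,\ell/2)$ lie in $\mathcal P$, and $s\le\ell^{0.6}$ is squarefree and prime to $p\cdot C!$. The principal character contributes $\gg\ell^{1.6}/\log^2\ell$. For the other characters, P\'olya--Vinogradov bounds the sum over $s$ by $O(\ell^{0.55}\log\ell)$. By Cauchy--Schwarz and orthogonality they contribute $O(\ell^{1.55})$ in all.

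(ii) It suffices to show that $\sum_{q\in\mathcal P,\,q\nmid Q}|1-\chi(q)|^2\ge40\log\ell$ for every $\chi\ne1$ modulo $Q$. For then $\prod|1+\chi(q)|/2\le\ell^{-5}$, and orthogonality applies.

Suppose this fails for some $\chi$. Put $z=\log^2\ell$ and let $\mathcal A$ be the set of $n<\ell$ with no prime factor $\le z$, so that $\#\mathcal A\gg\ell/\log z$. As $pQ$ has $O(\log\ell)$ prime factors, Cauchy--Schwarz gives
\[
\sum_{n\in\mathcal A}|1-\chi(n)|\le\ell\sum_{z<q<\ell}\frac{|1-\chi(q)|}{q-1}\ll\frac{\ell}{\sqrt{\log\ell}}=o(\#\mathcal A).
\]
On the other hand, $\sum_{\mathcal A}\chi(n)=\sum_d\mu(d)\chi(d)\sum_{n<\ell/d}\chi(n)$, where $d$ runs over products of primes $\le z$. The modulus is $O(\ell^{3.6})$ and is squarefree up to a bounded factor. So Burgess' bound \cite{Burgess} saves a power of $\ell$ when $d\le\ell^{0.01}$. By Rankin's trick the other $d$ contribute $O(\ell^{1-0.01/\log z}\log^3z)$. Hence $\sum_{\mathcal A}\chi(n)=o(\#\mathcal A)$, a contradiction.
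\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ded}]
Suppose there are infinitely many such primes. Choose two of them, $p<p'$, giving the same value, with $N=p'-p$ divisible by a very large factorial. Let $\ell$ be the least prime not dividing $pN$. Then $\ell$ is large and $\ell<p'$. Put $r=p/p'\in\F_\ell^*$, so that $r\neq1$. Below, \emph{bounded} means bounded in terms of $M$.

Let $\mathcal V$ be the $\Gamma(M)$-orbit of $e_2$, and $\psi^*(i,j)=\psi(i,p\ell^{-1}j)$, the inverse being taken modulo $M$. For $v,w\in\mathcal V$ and a line $L$ modulo $\ell$, put
\[
D_{v,w}(L)=Z(\psi^*_L;v,w),\qquad z_{v,w}(L)=\det(L,w)/\det(L,v).
\]
Both are invariant under $\Gamma(M)$, acting on $v$, $w$ and $L$ together.

\medskip\noindent\emph{Step 1. Suppose $m_0=|\det(v,w)|$ is a bounded non-zero multiple of an integer $t$ as in Lemma~\ref{lem:smooth}(ii). Then $D_{v,w}$, viewed as a function of $z_{v,w}\in\F_\ell^*$, is invariant under multiplication by $r$.}

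We may assume that $w=e_2$ and $v=(m_0,n_0)$. Note that $m_0M\mid N$. Put $m=\ell m_0$, and let $n=n_0+m_0Ms$ be prime to $\ell$. Lemma~\ref{lem:smooth}(ii) gives $k>0$ with $kM\mid N$ and $k\equiv pn\pmod{mM}$.

For $\pi\in\{p,p'\}$, the admissible vector $(m,k)$ spans a line modulo $\pi$ that is not an axis. Cut the first quadrant along this vector. The sum $Z$ for that line becomes
\[
\sum_{h>0,\ j\ge0}\psi\Big(\frac{mj+\pi h}{k},\,j\Big)+\sum_{i>0,\ h\ge0}\psi\Big(i,\,\frac{ki+\pi h}{m}\Big),
\]
where both sums are evaluated through their generating functions. The first sum is the same for $p$ and $p'$, because $kM\mid N$. Hence so is the second.

The second sum equals $Z(\psi';(m,n_\pi),e_2)$, where $\psi'(i,j)=\psi(i,pj)$ and $n_\pi\equiv k/\pi\pmod{mM}$. Here $n_p=n$, while $n_{p'}\equiv n\pmod{m_0M}$ and $n_{p'}\equiv rn\pmod\ell$. Finally, the map $(i,j)\mapsto(i,\ell j-Msi)$ sends $(m,n)$ to $\ell v$ and $\psi'$ to $\psi^*_L$, where $L$ is spanned by $(1,-Ms)$. So $Z(\psi';(m,n),e_2)=D_{v,w}(L)$, with $z_{v,w}(L)=1/n$. The same applies to $n_{p'}$, and the claim follows.

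\medskip\noindent\emph{Step 2. If $\det(v,w)$ is bounded and non-zero, there are $\alpha_{v,w},\beta_{v,w}\in\F_2$ such that}
\begin{equation}\label{eqn:affine}
D_{v,w}(L)=\alpha_{v,w}\ind z_{v,w}(L)+\beta_{v,w}\qquad(v,w\notin L),
\end{equation}
\emph{where $\ind:\F_\ell^*\to\F_2$ is the non-trivial homomorphism.}

Write $D_{v,w}(L)=H(z)$ with $z=z_{v,w}(L)$. By Step 1, $H(rz)=H(z)$. Given $\tau\in\F_\ell^*$, choose $t$ as in Lemma~\ref{lem:smooth}(i) with $Mt\det(v,w)\equiv\tau$, and put $w'=w+Mt\det(v,w)v$. An element of $\Gamma(M)$ fixes $v$ and sends $w$ to $w'$, so $D_{v,w'}(L)=H(z+\tau)$. By \eqref{eqn:cocycle}, $D_{w,w'}(L)$ equals $H(z)+H(z+\tau)$ up to a constant.

By Step 1 this is invariant when $y=(z+\tau)/z$ is multiplied by $r$. That operation multiplies $z$ by $\theta=(y-1)/(ry-1)$. As $\tau$ is arbitrary, we obtain
\[
H(yz)+H(z)=H(y\theta z)+H(\theta z)\qquad(z\in\F_\ell^*,\quad y\ne0,1,1/r).
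\]
For large $\ell$ we can choose $y$ so that $y$ and $\theta$ are both primitive roots. Indeed, by Weil's bound the number of such $y$ is at least a positive multiple of $\ell-O(4^{k}\sqrt\ell)$, where $k$ is the number of prime factors of $\ell-1$. Then $H(yz)+H(z)$ is constant, which gives \eqref{eqn:affine}.

\medskip\noindent\emph{Step 3. Let $L_0$, $L_1$ be spanned by $(1,0)$, $(1,1)$, and put $\psi^\sharp=\psi^*_{L_0}+\psi^*_{L_1}$. Then}
\begin{equation}\label{eqn:vanish}
Z(\psi^\sharp;\gamma e_2,e_2)=0\qquad\text{for all }\gamma\in\Gamma(\ell M).
\end{equation}

Write $\gamma$ as a word in fixed generators of $\Gamma(M)$. Apply each partial product to a suitable one of five fixed elements of $\mathcal V$. This gives a path from $e_2$ to $\gamma e_2$ that avoids $L_0$ and $L_1$, in which consecutive vertices are distinct, and any three consecutive vertices have bounded determinants. Substituting \eqref{eqn:affine} in \eqref{eqn:cocycle} shows that consecutive edges have the same $\alpha$.

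Now sum \eqref{eqn:affine} along the path, for $L=L_0$ and for $L=L_1$. The terms in $\ind$ telescope to zero, because $\gamma e_2\equiv e_2\pmod\ell$. The remaining terms do not depend on $L$. This proves \eqref{eqn:vanish}.

\medskip\noindent\emph{Step 4. A normalization.}
Since $\psi^\sharp(0)=0$, the value $Z(\psi^\sharp;\gamma v,v)$ is independent of the admissible vector $v$. So \eqref{eqn:vanish} remains true when $\psi^*$ is replaced by $f=(\psi^*\circ g)^\flat$, for any $g\in\Gamma(\ell M_0)$. Put $e(u)=f(u)+f(-u)$. Let $M'=2^{\nu'}M_0$ be a period of $e$, with $\nu'\ge1$ minimal.

By (b), there are $u$ and $d$, with $u$, $d$, $u+d\notin2\Z^2$, such that $e(u+\frac{M'}2d)\neq e(u)$. (For $\nu'\ge2$, use that the two permitted classes of $d$ generate $\Z^2/2\Z^2$.) As $g$ is arbitrary modulo $2$, we may arrange that
\begin{equation}\label{eqn:top}
e(i,j+M'/2)\ne e(i,j)\qquad\text{for some $j$ and some odd $i$.}
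\end{equation}

\medskip\noindent\emph{Step 5. A modular unit.}
Lift $f$ to an integer-valued function $\tilde f$ of period $M$ that satisfies \eqref{eqn:adm} for $v=e_2$. For any lift $f_0$ we may take $\tilde f(u)=M_0f_0(u)-\sum_kf_0(u+2^\nu ke_2)$. Put $\Psi=\tilde f_{L_0}-\tilde f_{L_1}$ and $M_1=\ell M$. With $q=e^{2\pi i\tau/M_1}$ and $\zeta_1=e^{-2\pi i/M_1}$, let
\[
U(\tau)=\prod_{i>0}\ \prod_{j\bmod M_1}(1-q^i\zeta_1^j)^{\Psi(i,j)+\Psi(-i,-j)} .
\]
Up to a constant this is a product of Siegel functions. The terms involving the second Bernoulli polynomial cancel, since $\Psi$ sums to zero on vertical lines.

Let $\gamma\in\Gamma(M_1)$ have first column $(n,m)$ with $m>0$. By the transformation law for these functions \cite[Chapter VIII]{Schoe}, $\log U(\gamma\tau)-\log U(\tau)$ is $\pm2\pi i$ times the Dedekind sum
\[
\sum_{i\bmod mM_1}\ \sum_{j\bmod M_1}\Psi(i,j)\Big(\!\Big(\frac i{mM_1}\Big)\!\Big)\Big(\!\Big(\frac{mj-ni}{mM_1}\Big)\!\Big).
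\]
This sum is $Z(\Psi;(m,n),e_2)$, defined as before but over $\Q$. The two boundary rays give cancelling corrections because $(m,n)\equiv e_2\pmod{M_1}$, and $\Psi(0)=0$. By \eqref{eqn:adm} its denominator is odd, and by \eqref{eqn:vanish} its numerator is even. After multiplying $\Psi$ by an odd integer, $\sqrt U$ is therefore a modular function for $\Gamma(M_1)$.

Its coefficients have bounded denominators \cite[Theorem 3.52]{Shimura}, and its square is integral, so it is integral by Gauss' lemma. Modulo squares of integral series, $U$ may be regrouped as the analogous product of level $\ell M'$, with exponents $e_{L_0}+e_{L_1}$. The logarithmic derivative of that product, in its own parameter, therefore vanishes modulo $2$.

Put $C_i(\zeta)=\sum_{j\bmod M'}e(i,j)\zeta^j\in\ol\Z_2/2$. For $n$ prime to $2\ell$, the $n$-th coefficient of the logarithmic derivative is $(1+\xi^n)\sum_{ik=n}C_i(\zeta^k)$, where $\xi$ has order $\ell$ and $\zeta$ has order $M'$. As $1+\xi^n$ is a unit, conjugation gives
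\begin{equation}\label{eqn:coeff}
\sum_{ik=n}C_i(\zeta^k)=0\qquad\text{for every $\zeta$ of order $M'$.}
\end{equation}

\medskip\noindent\emph{Step 6. The contradiction.}
Let $P_{\alpha,\beta}$ now denote the components of $e$. For $\eta$ of order $2^{\nu'}$,
\[
C_i(\beta^{-1}\eta)=\sum_\alpha\alpha^i\widehat P_{\alpha,\beta}(i),\qquad \widehat P_{\alpha,\beta}(i)=\sum_{j\bmod2^{\nu'}}P_{\alpha,\beta}(i,j)\eta^j .
\]
The sum $\widehat P_{\alpha,\beta}(i)$ vanishes exactly when $P_{\alpha,\beta}(i,\cdot)$ has period $2^{\nu'-1}$. By \eqref{eqn:top}, it is non-zero for some $(\alpha,\beta)$ and some odd $i$. Choose such a pair with the order $B$ of $\beta$ as large as possible.

Put $k_0=M_0/B$, and take $n=k_0n'$ in \eqref{eqn:coeff}, with $n'$ prime to $\ell M'$. By maximality of $B$, only the terms with $k_0\mid k$ survive. Induction on $n'$ gives $C_{n'}(\zeta^{k_0})=0$ for all such $n'$ and $\zeta$. Thus $\sum_\alpha\alpha^i\widehat P_{\alpha,\beta}(i)=0$ for all $i$ prime to $\ell M'$.

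By (a) this sum has at most two terms, say for $\alpha$ and $\alpha'$. Fix $i$ modulo $2^{\nu'}$, and take $i\equiv1$ and $i\equiv-1\pmod{M_0}$. As $\alpha/\alpha'\ne\alpha'/\alpha$, each $\widehat P_{\alpha,\beta}(i)$ vanishes. This contradicts our choice of $(\alpha,\beta)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cusp}}
We write quadratic Hilbert symbols additively, with values in $\F_2$.

\begin{lem}\label{lem:ross}
Let $x^p+y^p=1$ with $xy\ne0$, and let $\zeta^p=\zeta'^p=1$. The symbol $(1-\zeta x,1-\zeta'y)$ vanishes at every place of $K(\zeta,\zeta')$ not above $2$.
\end{lem}
\begin{proof}
At a real place $\zeta=\zeta'=1$, and $x$, $y$ cannot both exceed $1$. Let $v$ be an odd place. Suppose $x$ and $y$ are integral at $v$. If $1-\zeta x$ is not a unit then $y\equiv0$, so $1-\zeta'y$ is a square. The same holds with the entries exchanged, and the symbol of two units vanishes. Suppose instead that $v(x)=v(y)<0$. Then $(-y/x)^p\equiv1$, so $-y/x$ is a square, and the symbol is $(-x,x)=0$.
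\end{proof}

Let $W$ be the Witt ring of a finite field $k$ of characteristic $2$. Extend its Frobenius to $W[X]$ by $\varphi(X)=X^2$. For $\ol g\ne0$ define $\delta g\in k(X)$ by
\[
g^2/\varphi(g)\equiv1+2\,\delta g\pmod4 .
\]
Then $\delta(gg')=\delta g+\delta g'$. For units of $W$, the Hilbert symbol is given by the classical formula $(u,u')=\Tr_{k/\F_2}(\delta u\,\delta u')$.

\begin{lem}\label{lem:local}
Let $F\in W[X]$ be monic, $f=1-sX$ with $s$ a root of unity of odd order, and $g\in W[X]$. Suppose $\ol F$ is prime to $X\ol f\ol g$. The sum of the symbols $(f,g)$ over the fields defined by the irreducible factors of $F$, counted with multiplicity, equals
\[
\Tr_{k/\F_2}\ \sum_{\ol F(\alpha)=0}\Res_\alpha\ \delta F\,\delta f\,\delta g\,\frac{dX}{X}.
\]
\end{lem}
\begin{proof}
First let $\ol F$ be separable. Put $\partial=X\,d/dX$ and $\theta_g=\partial\ol g/\ol g$. From the definition,
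\[
\delta f=\theta_f,\qquad\partial\delta g=\theta_g+\theta_g^2 .
\]
Let $a=[\alpha](1+2\xi)$ be a root of $F$, where $[\alpha]$ is the Teichm\"uller lift. Then
\[
\delta(g(a))=(\delta g+\xi^2\theta_g^2)(\alpha),\qquad
\delta(X-a)=\frac{\alpha}{X+\alpha}+\frac{\xi^2\alpha^2}{(X+\alpha)^2}.
\]
Put $\Phi=\delta f\,\delta g$. The terms $\xi^4\theta_f^2\theta_g^2$ and $\xi^2\theta_f\theta_g$ have the same trace. So the symbol at $a$ is the trace of $(\Phi+\xi^2(\Phi+\partial\Phi))(\alpha)$, and this element is the residue at $\alpha$.

In general, adding a high power of $F$ to $g$ changes neither side, so we may assume that $g$ is monic. By Dirichlet's theorem in $k[X]$, for large $N$ there is a monic $F'\equiv F\pmod{(Xfg)^N}$ with $\ol{F'}$ irreducible and $\deg F'\equiv\deg F\pmod2$. We claim that neither side changes when $F$ is replaced by $F'$.

For the symbols, apply the Weil reciprocity law to $\{F'/F,f,g\}$ modulo $2$. The function $F'/F$ equals $1$ at the zeros of $fg$ and is a square at $\infty$, so only the zeros of $FF'$ contribute. For the residues, the form $\delta(F'/F)\,\delta f\,\delta g\,dX/X$ has poles only at the zeros of $\ol F\,\ol{F'}$, and we apply the residue theorem.
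\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
Take a non-trivial solution over a field $K$ of odd degree $d$, with $p>2^d$ and with no cuspidal prime above $2$. Let $F\in\Z_2[X]$ be the characteristic polynomial of $x$. Units of $\Z_2[X]/F^3$ and of $\OO_K\otimes\Z_2$ have unique $p$-th roots. So there is $Y\in\Z_2[X]$ with $Y^p\equiv1-X^p\pmod{F^3}$ and $Y(x)=y$. Put
\[
\Omega=\delta F\,\frac{dX}X,\qquad A=\frac{sX}{1+sX},\qquad B=\frac{tY}{1+tY}.
\]
Then $\delta(1-[s]X)=A$ and $\delta(1-[t]Y)=B+\delta Y\cdot B^2$. Define
\[
R(s,t)=\sum_{\ol F(\alpha)=0}R_\alpha,\qquad R_\alpha=\Res_\alpha\ A\,(B+\delta Y\cdot B^2)\,\Omega .
\]
We apply Hilbert reciprocity in each factor of $K[Z]/(Z^p-1)$. With Lemmas~\ref{lem:ross} and~\ref{lem:local} it gives
\begin{equation}\label{eqn:null}
\sum_{\zeta\in\mu_p(\ol\F_2)}R(\zeta,\zeta^k)=0\qquad\text{for all }k .
\end{equation}

Now $R=\sum_{i,j\ge1}\psi(i,j)s^it^j$, where
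\[
\psi(i,j)=\sum_\alpha\Res_\alpha\ X^iY^j(1+\mathbf 1_{2\mid j}\,\delta Y)\,\Omega\ \in\F_2 .
\]
The poles of $\Omega$ have order at most $2d$, so this formula defines a function on $\Z^2$ whose period is bounded in terms of $d$. Only finitely many $\psi$ can therefore occur. The left-hand side of \eqref{eqn:null} is $Z(\psi_L;e_1,e_2)$ for the line $i+kj\equiv0\pmod p$, apart from the contribution of the horizontal axis, which does not depend on $k$. So Theorem~\ref{thm:ded} bounds $p$, once we have checked its hypotheses.

The spectrum consists of pairs $(\alpha,\beta)$ with $\ol F(\alpha)=0$ and $\beta=Y(\alpha)$. These satisfy $\alpha\beta\ne0$ and $\alpha^p+\beta^p=1$. Thus $e_1$ and $e_2$ are admissible. Since $p>2^d$, the value of $\beta$ determines $\alpha$, which is (a).

It remains to prove (b), and it is here that we use that $d$ is odd. Some root $\alpha$ of $\ol F$ has odd multiplicity $m$ and odd degree over $\F_2$. The pair $(\alpha^{-1},\beta^{-1})$ is not in the spectrum, since $\alpha^{-p}+\beta^{-p}=1$ would force $\alpha^p\in\F_4\setminus\F_2$.

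Near $\alpha$, write $F=(X-[\alpha])^m\,u\,(1+2h)$ with $u$ a unit. Then
\[
\delta F=\frac{\alpha}{X+\alpha}+\delta u+\ol h^{\,2}.
\]
A square cannot cancel a simple pole, so $\Omega$ has a pole at $\alpha$. Call its order $\mu+1$.

Let $A_0$, $B_0$ be the values of $A$, $B$ at $X=\alpha$. If $X=\alpha(1+\varepsilon)$ then $A=A_0(1+\varepsilon)/(1+A_0\varepsilon)$, and similarly for $B$. Hence $R_\alpha$ is a polynomial in $A_0$, $B_0$ of degree at most $\mu+3$. The coefficient of $A_0^{\mu+1}B_0$ is the leading coefficient of $\Omega$, so is non-zero. If $\mu=0$ then the coefficient of $A_0B_0^2$ is non-zero too, because $\delta Y(\alpha)=\alpha^p/(1+\alpha^p)\neq0$.

The generating function of $\psi^\flat$ is $R+G+G^2$, where $G$ is that of $\sum_{k=1}^{\nu}\psi(2^ku)$. Suppose (b) fails. As the inverse pair is absent, the component $P_{\alpha,\beta}$ of $\psi^\flat$ is then constant on $\Z^2\setminus2\Z^2$. It is also constant on $2\Z^2$. Hence
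\[
R_\alpha+c_1A_0B_0+c_2A_0^2B_0^2=G_\alpha+G_\alpha^2
\]
for constants $c_1$, $c_2$ and a polynomial $G_\alpha$ in $A_0$, $B_0$, of degree at most $\max(\mu+3,4)/2$. Every monomial of larger degree on the right is a square. But the left contains $A_0^{\mu+1}B_0$ if $\mu\ge1$, and $A_0B_0^2$ if $\mu=0$. This contradiction proves (b), and completes the proofs of Theorems~\ref{thm:cusp} and~\ref{thm:main}.
\end{proof}

\end{document}
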